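\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pj}{\mathcal{P}}
\newcommand{\yin}{y^{\rm in}}
\newcommand{\yout}{y^{\rm out}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{\bf Inelasticity of head-on collisions in FPU lattices:\\ a characterization of the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For Fermi--Pasta--Ulam lattices with an analytic potential and a nonzero cubic term, we prove that small solitary waves collide head-on elastically only if the potential is that of Toda. For every other such potential, we describe the collision globally in time and compute the radiated energy to leading order, with an explicit constant. The proof passes through a collision law for waves of large amplitude in lattices of small anharmonicity, which also applies to precompressed granular chains.
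\end{abstract}

\section{Introduction}

A chain of identical particles with nearest-neighbour interactions is governed by the Fermi--Pasta--Ulam (FPU) equations
\begin{equation}\label{FPU}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}),\qquad n\in\Z,
\end{equation}
which conserve the energy $H=\sum_n\left(\frac12p_n^2+V(r_n)\right)$. Here $V(0)=V'(0)=0$ and $V''(0)>0$. If $V'''(0)\neq0$, we can rescale so that $V'(r)=r+r^2+O(r^3)$. The two classical examples are the $\alpha$-chain, with $V'(r)=r+r^2$, and the Toda lattice, with
\begin{equation}\label{Toda}
V_{\rm T}'(r)=\tfrac12\left(e^{2r}-1\right).
\end{equation}
All these lattices carry solitary waves of amplitude $O(\e^2)$ and width $O(\e^{-1})$, which are close to the Korteweg--de Vries (KdV) solitons of Zabusky and Kruskal \cite{ZK}. In the Toda lattice, two solitary waves leave a collision unchanged except for shifts \cite{Hi,To}. The question studied here is whether any other FPU lattice has this property.

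Friesecke and Pego \cite{FP} constructed the small solitary waves and proved their asymptotic stability. Mizumachi extended stability to the energy space \cite{Mi1} and to ordered trains of waves \cite{Mi2}. The works closest to ours are those of Hoffman and Wayne. They proved that two counter-propagating waves survive their collision up to a small remainder \cite{HW1}, and constructed solutions that converge to a sum of two waves in one direction of time \cite{HW2}. Their bounds on the remainder are upper bounds, so they do not exclude an elastic collision. Justifications of the KdV limit, from \cite{SW} to the recent papers \cite{HJ,KL}, do not decide the question either, because that limit is the same for $V$ and $V_{\rm T}$.

For unidirectional dispersive equations, inelasticity was proved by Martel and Merle \cite{MM1,MM2} for the quartic KdV equation, and by Martel, Merle and Mizumachi \cite{MMM} for the BBM equation. Mu\~noz \cite{Mu} showed that the integrable nonlinearities are the only exceptions in a large class of generalized KdV equations. For water waves, the residual of a head-on collision has been computed formally \cite{SM} and numerically \cite{CG}. We know of no earlier proof of inelasticity for the lattice \eqref{FPU} with a smooth potential.

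We prove three theorems. The first gives the deformation of two waves of large amplitude that collide in a lattice of small anharmonicity. The second converts this deformation into a loss of energy as $t\to+\infty$. The third and principal one treats a fixed analytic potential $V\neq V_{\rm T}$ and shows that the loss is always positive for small waves. For instance, two waves $r_n\approx\frac12k_\pm^2\sech^2(k_\pm(n\mp c_\pm t))$ of the $\alpha$-chain, with $k_\pm\to0$ at a fixed ratio, radiate the energy
\begin{equation}\label{alpha}
\frac{8}{2835}\,k_+^2k_-^2\left(k_+^7+k_-^7\right)(1+o(1)).
\end{equation}

Our starting point is the idea of Dumas and Pelinovsky \cite{DP}, who justified the log--KdV equation for precompressed granular chains. They take the anharmonicity as the small parameter and leave the amplitude arbitrary, so that the whole nonlinearity survives in the long-wave limit. We use this to avoid a high-order expansion. The difference $V-V_{\rm T}$ may be invisible up to an arbitrarily high power of $\e$. We magnify it by a free parameter $s$ until it enters the limit equation, which gives a large-amplitude problem of the kind considered in \cite{DP}. In that problem the defect of the collision appears at first order. The defect is holomorphic in $s$ and vanishes exactly at $s=0$, the Toda lattice. The Schwarz lemma then determines it at the tiny value of $s$ that corresponds to $V$.

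We also take from \cite{DP} the splitting into low and high frequencies, and the energy expanded around a travelling wave, which varies only on the time scale $\e^{-3}$. The construction of multi-solitons from $t=-\infty$ follows \cite{Ma,CL}. Exponential weights are used as in \cite{PW,FP,Mi2}. Comparison of FPU lattices with the Toda lattice is an old idea, see for example \cite{BCP,HW3}.

Section 2 states the theorems. Section 3 constructs the solitary waves, and Section 4 computes their collision. Section 5 carries out the comparison with the Toda lattice. Section 6 follows the solution as $t\to+\infty$, and Section 7 proves that the incoming solution is unique. Section 8 comments on the scope of the results.

\section{Main results}

We begin with lattices of small anharmonicity, $V'(w)=w+\e^2g_\e(w)$. In the variables $y_{2n}=r_n$ and $y_{2n-1}=-p_n$, system \eqref{FPU} becomes
\begin{equation}\label{lat}
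\dot y+Dy+\e^2D\big(\chi g_\e(y)\big)=0,\qquad (Dy)_j:=y_{j+1}-y_{j-1},
\end{equation}
where $\chi$ is the indicator function of the even integers. The reflection $y_j\mapsto(-1)^jy_{-j}$ preserves \eqref{lat} and exchanges the directions of propagation. We use the scaled norm and energy
$$
\|y\|^2:=\frac\e2\sum_{j\in\Z}|y_j|^2,\qquad H_\e:=\e H .
$$
Our standing assumption is the following.

\medskip\noindent
{\bf (A)} The functions $g_\e$ and $g$ are bounded and holomorphic in an open set $\Omega\subset\mathbb C$, are real on the real axis, and are $O(w^2)$ at $w=0$. As $\e\to0$, $g_\e\to g$ uniformly in $\Omega$. For two numbers $\lambda_\pm>0$, the equations
\begin{equation}\label{ode}
\tfrac1{12}U''-\lambda_\pm U+g(U)=0
\end{equation}
have nonzero, real, even solutions $U_\pm$ that decay at infinity. All sums $U_+(\xi)+U_-(\xi')$ lie in a compact interval contained in $\Omega$.
\medskip

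For $\lambda$ near $\lambda_\pm$, Proposition \ref{waves} provides a solitary wave of speed $c(\lambda)=(1+\lambda\e^2)^{1/2}$. It has a profile $W$ on even sites and a profile $P$ on odd sites, both close to $U_\pm$. Fix $n_0\in[0,1)$, put $x_j:=\e(j/2-n_0)$, and define
$$
Z_\pm(\lambda,X)_j:=\begin{cases}W(\pm x_j-X),& j\text{ even},\\ \pm P(\pm x_j-X),& j\text{ odd}.\end{cases}
$$
By a \emph{wave} we mean a solution $Z_\pm(\lambda,X(t))$ with $\dot X=\e c(\lambda)$. The two incoming waves are
$$
Y_\pm(t):=Z_\pm(\lambda_\pm,\e c_\pm t),\qquad c_\pm:=c(\lambda_\pm).
$$
Their centres meet at $n=n_0$ when $t=0$. Arbitrary phases reduce to this case by translations in $t$ and $n$, and all estimates below are uniform in $n_0$. For a function $f$ on $\R$, we write
$$
[f]_\pm(t)_j:=(\pm1)^jf(\pm x_j-\e c_\pm t).
$$
The effect of each wave on the other is expressed through the functions
\begin{equation}\label{Psi}
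\Psi_\pm(w):=\int_\R\big[g(w+U_\mp(\xi))-g(w)-g(U_\mp(\xi))\big]d\xi .
\end{equation}

\begin{theo}\label{T1}
Assume {\rm(A)} and set $t_0:=\e^{-3/2}$. For small $\e$, equation \eqref{lat} has a unique solution $\yin$ on $(-\infty,t_0]$ with $\|\yin-Y_+-Y_-\|=O(e^{-\e^{3/2}|t|})$ as $t\to-\infty$. At $t=t_0$,
$$
\big\|\yin-Y_+-Y_--\e^2\big([d_+]_++[d_-]_-\big)\big\|=o(\e^2),\qquad d_\pm:=-\tfrac14\partial_\xi\Psi_\pm(U_\pm).
$$
\end{theo}

\begin{rem}
The deformation $d_\pm$ is an infinitesimal shift exactly when $\Psi_\pm$ is linear on the range of $U_\pm$. The precompressed Hertzian chain of \cite{DP}, with its sound speed normalized to one, has $g(w)=(1+w)\log(1+w)-w$ and $U_\pm>0$. Since $g''$ is strictly decreasing, $\Psi_\pm''<0$. Hence its waves change shape in a collision, whatever their amplitudes.
\end{rem}

To reach $t=+\infty$ we need linear stability of the limiting solitons. For $(U,\lambda)=(U_\pm,\lambda_\pm)$, set
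$$
\A_\pm:=\tfrac12\partial_\xi L_\pm,\qquad L_\pm:=\lambda-\tfrac1{12}\partial_\xi^2-g'(U).
$$
Then $\A_\pm U'=0$ and $\A_\pm\partial_\lambda U=-\frac12U'$. Let $L^2_a$ be the space with norm $\|e^{a\xi}z\|_{L^2}$.

\medskip\noindent
{\bf (S)} For both signs, $\int U\partial_\lambda U\,d\xi\neq0$. Moreover, for every small $a>0$, there is a bounded real projection $\Pj_\pm$ of $L_a^2$ onto ${\rm span}\{U',\partial_\lambda U\}$ that commutes with $e^{\tau\A_\pm}$ and satisfies, for some $K,b>0$,
$$
\|e^{\tau\A_\pm}(1-\Pj_\pm)\|_{L_a^2\to L_a^2}\le Ke^{-b\tau},\qquad\tau\ge0 .
$$

\noindent
Pego and Weinstein \cite{PW} proved (S) for $g(w)=w^2$ and $g(w)=w^3$.

\begin{theo}\label{T2}
Assume {\rm(A)} and {\rm(S)}. For small $\e$, the solution $\yin$ is global. There are waves $Y_\pm^\infty$, with speeds $c_\pm^\infty$, such that $v:=\yin-Y_+^\infty-Y_-^\infty$ satisfies
\begin{equation}\label{local}
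\lim_{t\to+\infty}\ \sum_{\pm j/2\,\ge\, c_\pm^\infty t-R}|v_j(t)|^2=0\qquad\text{for every }R>0 .
\end{equation}
The energy lost by the two waves is
$$
H_\e(Y_+)+H_\e(Y_-)-H_\e(Y_+^\infty)-H_\e(Y_-^\infty)=(\Gamma+o(1))\,\e^4 ,
$$
where $\Gamma>0$ unless $\Psi_\pm$ is linear on the range of $U_\pm$ for both signs.
\end{theo}

\begin{rem}
After the scaling $(r,p)\mapsto\e^{-1}(r,p)$, Theorem \ref{T2} applies to the $\beta$-chain $V'(r)=r+r^3$. There $\Psi_\pm''=6\int U_\mp\neq0$, so $\Gamma>0$.
\end{rem}

Now let $V$ be a fixed potential, analytic near zero, with $V'(r)=r+r^2+O(r^3)$. The scaling $(r,p)\mapsto\e^{-2}(r,p)$ leads to \eqref{lat} with $g(w)=w^2$ and
\begin{equation}\label{sech}
U_\pm(\xi)=\tfrac12\kappa_\pm^2\sech^2(\kappa_\pm\xi),\qquad\kappa_\pm:=\sqrt{3\lambda_\pm},\qquad\int_\R U_\pm\,d\xi=\kappa_\pm .
\end{equation}
In this case $\Psi_\pm$ is linear, and the leading term in Theorem \ref{T2} vanishes. If $V\neq V_{\rm T}$, there are a unique integer $m\ge3$ and a unique $\beta\ne0$ such that
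\begin{equation}\label{beta}
V'(r)=V_{\rm T}'(r)+\beta r^m+O(r^{m+1}).
\end{equation}
In the next statement, waves and solutions are written in the original variables $(r,p)$.

\begin{theo}\label{T3}
Let $V$ be analytic near zero and satisfy \eqref{beta}. Fix $\lambda_\pm>0$. The following holds for all sufficiently small $\e$.
\begin{enumerate}
\item[(i)] Exactly one solution $u$ of \eqref{FPU} satisfies $\|u-Y_+-Y_-\|_{l^2}\to0$ as $t\to-\infty$.
\item[(ii)] This solution is global, and there are waves $Y_\pm^\infty$ such that $v:=u-Y_+^\infty-Y_-^\infty$ satisfies \eqref{local}.
\item[(iii)] The energy lost by the two waves is
$$
H(Y_+)+H(Y_-)-H(Y_+^\infty)-H(Y_-^\infty)=(\Gamma_++\Gamma_-+o(1))\,\e^{4m-1},
$$
where
\begin{equation}\label{Gamma}
\Gamma_\pm:=\frac{\beta^2}{16}\int_\R\left|\partial_\xi\sum_{l=2}^{m-1}\frac{l-1}{l+1}\binom ml\Big(\int_\R U_\mp^{m-l}\Big)U_\pm^l\right|^2d\xi>0 .
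\end{equation}
Moreover, $\frac12\|v(t)\|_{l^2}^2=(\Gamma_++\Gamma_-+o(1))\e^{4m-1}$ for all sufficiently large $t$.
\end{enumerate}
In particular, no solution converges in $l^2$ to $Y_++Y_-$ as $t\to-\infty$ and to a sum of two solitary waves as $t\to+\infty$.
\end{theo}

The last assertion follows from the others: by \eqref{local}, the two outgoing waves could only be $Y_\pm^\infty$, and $v$ does not tend to zero. Thus the Toda potential is the only analytic potential with $V''(0)>0$ and $V'''(0)\ne0$, up to scaling, whose small solitary waves collide elastically.

\begin{rem}
For $m=3$, formula \eqref{Gamma} gives $\Gamma_\pm=\frac2{315}\beta^2\kappa_\pm^9\kappa_\mp^2$. The $\alpha$-chain has $\beta=-\frac23$, which yields \eqref{alpha} with $k_\pm=\e\kappa_\pm$. If $\lambda_+=\lambda_-$ and $n_0=\frac12$, uniqueness and symmetry give $p_1\equiv0$, so the solution also describes reflection at a fixed end. A wave has energy $\frac13k^3(1+o(1))$. In the $\alpha$-chain it therefore loses the fraction $\frac8{945}k^8(1+o(1))$ of its energy in a reflection.
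\end{rem}

Throughout, $C$ denotes constants independent of $\e$. We put $\gamma:=\min_\pm\sqrt{\lambda_\pm}$ and fix $a\in(0,\gamma/8]$, small enough for (S) whenever (S) is assumed.

\section{Solitary waves with a complex parameter}

Let $h_\e\to h$ be a second family of functions with the properties required of $g_\e\to g$ in (A). In this section and the next, the nonlinearity in \eqref{lat} is
$$
g_{\e,s}:=g_\e+sh_\e,\qquad s\in\mathbb C,
$$
and solutions may be complex. Theorems \ref{T1} and \ref{T2} use only $s=0$.

Let $A_\e$ denote averaging over $[\xi-\e/2,\xi+\e/2]$. The equations for decaying profiles are
$$
cW=A_\e P,\qquad cP=A_\e\big(W+\e^2g_{\e,s}(W)\big).
$$
Eliminating $P$ gives $W=K_\e g_{\e,s}(W)$, where $K_\e$ is the Fourier multiplier with symbol
$$
\hat K_\e(k)=\frac{\e^2\Lambda(\e k)}{1+\lambda\e^2-\Lambda(\e k)},\qquad\Lambda(k):=\frac{4\sin^2(k/2)}{k^2}.
$$
For $\e=0$ we set $\hat K_0(k):=(\lambda+k^2/12)^{-1}$ and $g_{0,s}:=g+sh$. Let $\mathcal X$ be the space of even functions $W$ with $\cosh(\gamma\xi)W\in H^3(\R;\mathbb C)$.

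\begin{prop}\label{waves}
There is $s_0>0$ such that, for small $\e\ge0$ and complex $(\lambda,s)$ with $|\lambda-\lambda_\pm|,|s|<2s_0$, the equation $W=K_\e g_{\e,s}(W)$ has a unique solution in a fixed neighbourhood of $U_\pm$ in $\mathcal X$. It is holomorphic in $(\lambda,s)$, and real when these are real. As $\e\to0$, both $W$ and $P$ converge in $\mathcal X$ to the solution for $\e=0$. The convergence is uniform for $|\lambda-\lambda_\pm|,|s|\le s_0$ and holds for all derivatives in $\lambda$.
\end{prop}

\begin{proof}
We first show that $\hat K_\e\to\hat K_0$ uniformly in the strip $|{\rm Im}\,k|\le\gamma$. Recall that $1-\Lambda(k)=k^2/12+O(k^4)$. Take $R$ large and $\delta$ small. For $|{\rm Re}\,k|\le R$, convergence follows from this expansion, since $\lambda+k^2/12$ stays away from zero. For $R\le|{\rm Re}\,k|\le\delta/\e$, the same expansion gives $|\hat K_\e|\le CR^{-2}$. For $|{\rm Re}\,k|\ge\delta/\e$, the modulus of $\Lambda(\e k)$ stays below a constant less than one, so $\hat K_\e=O(\e^2)$. This proves the claim, and hence $K_\e\to K_0$ in operator norm on $\mathcal X$.

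The holomorphic maps $F_\e(W,\lambda,s):=W-K_\e g_{\e,s}(W)$ therefore converge uniformly to $F_0$ near $(U_\pm,\lambda_\pm,0)$, together with their derivatives. At that point $F_0$ vanishes, and $Q:=\partial_WF_0=1-K_0g'(U_\pm)$ is a compact perturbation of the identity. An element of its kernel is a decaying solution of $L_\pm z=0$, hence a multiple of the odd function $U_\pm'$. Thus $Q$ is invertible on $\mathcal X$, and $W\mapsto W-Q^{-1}F_\e$ is a uniform contraction of a small ball around $U_\pm$. This gives the assertions about $W$. Those about $P$ follow because $A_\e\to1$ strongly, and Cauchy's formula handles the derivatives in $\lambda$.
\end{proof}

In particular, $W$, $P$ and their derivatives of order at most two in $(\xi,\lambda)$ are bounded by $Ce^{-\gamma|\xi|}$. We write $U_{\pm,s}$ for the solution with $\e=0$ and $\lambda=\lambda_\pm$. By its differential equation, all its derivatives are $O(e^{-\gamma|\xi|})$. For a fixed potential with $V'''(0)\neq0$, local uniqueness shows that our waves are those of \cite{FP}.

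\section{Collision analysis at small anharmonicity}

The goal of this section is Theorem \ref{T1}. We shall use the elementary bounds
\begin{gather}
\|y\|_{l^\infty}\le2\e^{-1/2}\|y\|,\qquad\|(f(x_j-X))_{j}\|\le C\|f\|_{H^1},\label{F1}\\
\|e^{\eta x}e^{tD}y\|\le\exp\big(2|t|\sinh(|\eta|\e/2)\big)\|e^{\eta x}y\|,\qquad\eta\in\R,\label{F2}\\
\|e^{-tD}[f]_\pm(0)-[f]_\pm(t)\|\le C_f\,\e^3|t|\qquad\text{for $f$ in the Schwartz class}.\label{F3}
\end{gather}
The sampling inequality in \eqref{F1} is Lemma 5.1 of \cite{DP}. The bound \eqref{F2} holds because the symmetric part of $e^{\eta x}De^{-\eta x}$ has norm $2\sinh(|\eta|\e/2)$. The bound \eqref{F3} holds because $e^{tD}$ is unitary and $\|(\partial_t+D)[f]_\pm\|=O(\e^3)$.

We allow for shifts of the outgoing waves. Let $\theta_\pm=\theta_\pm(\e)$ be real numbers, independent of $s$, with limits $\theta_\pm^0$ as $\e\to0$. Put
$$
\tilde Y_\pm(t):=Z_\pm(\lambda_\pm,\e c_\pm t+\e^2\theta_\pm),\qquad\|y\|_*:=\|\cosh(2ax)y\| .
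$$
Let $\Psi_{\pm,s}$ be given by \eqref{Psi} with $g+sh$ and $U_{\mp,s}$ in place of $g$ and $U_\mp$.

\begin{prop}\label{collision}
For small $\e$ and $|s|\le s_0$, there are solutions $\yin$ on $t\le0$ and $\yout$ on $t\ge0$, holomorphic in $s$, such that
\begin{equation}\label{inout}
\|\yin-Y_+-Y_-\|_*\le C\e^2e^{-\gamma\e|t|/2},\qquad\|\yout-\tilde Y_+-\tilde Y_-\|_*\le C\e^2e^{-\gamma\e|t|/2}.
\end{equation}
At $t=0$, uniformly in $s$, we have $\|\yin-\yout\|_*\le C\e^2$ and
\begin{equation}\label{jump}
\Big\|\yin-\yout-\e^2\sum_\pm[d_{\pm,s}]_\pm\Big\|=o(\e^2),\qquad d_{\pm,s}:=\theta_\pm^0U_{\pm,s}'-\tfrac14\partial_\xi\Psi_{\pm,s}(U_{\pm,s}).
\end{equation}
\end{prop}

\begin{proof}
Put $Y:=Y_++Y_-$ and $N:=g_{\e,s}(Y)-g_{\e,s}(Y_+)-g_{\e,s}(Y_-)$. We seek $\yin=Y+v$ with
\begin{equation}\label{duh}
v(t)=-\e^2\int_{-\infty}^te^{(t'-t)D}D\chi\big[N+g_{\e,s}(Y+v)-g_{\e,s}(Y)\big](t')\,dt'.
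\end{equation}
On even sites,
$$
N=W_+(\xi_+)W_-(\xi_-)\int_0^1\!\!\int_0^1g_{\e,s}''\big(\vartheta W_+(\xi_+)+\vartheta'W_-(\xi_-)\big)\,d\vartheta\,d\vartheta',
$$
where $W_\pm$ are the two profiles and $\xi_\pm:=\pm x-\e c_\pm t$. Since $|\xi_+|+|\xi_-|\ge|x|+\e|t|/2$, this expression and its $x$-derivative are bounded by $Ce^{-\gamma|x|-\gamma\e|t|/2}$. Hence
\begin{equation}\label{source}
\|D\chi N(t)\|_*\le C\e\,e^{-\gamma\e|t|/2}.
\end{equation}
By \eqref{F2}, the norm of $e^{tD}$ with respect to $\|\cdot\|_*$ is at most $Ce^{3a\e|t|}$, and $3a<\gamma/2$.

Use the norm $\sup_{t\le0}e^{\gamma\e|t|/2}\|v(t)\|_*$. The term of \eqref{duh} containing $N$ is $O(\e^2)$ in this norm. On a ball of radius $C\e^2$, the arguments of $g_{\e,s}$ stay in a compact subset of $\Omega$ by \eqref{F1}, and the other term has Lipschitz constant $O(\e^2/\e)=O(\e)$. The contraction principle gives a solution, holomorphic in $s$, which differs from the term containing $N$ by $O(\e^3)$. The solution $\yout$ is obtained in the same way, by integrating from $+\infty$.

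At $t=0$, Taylor's formula gives $\|Y_\pm-\tilde Y_\pm\|_*\le C\e^2$ and $Y_\pm-\tilde Y_\pm=\e^2\theta_\pm^0[U_{\pm,s}']_\pm+o(\e^2)$. The rest of $\yin(0)-\yout(0)$ equals
\begin{equation}\label{born}
-\e^2\int_\R\e^{-1}e^{tD}D\chi N(t)\,d\sigma+O(\e^3),\qquad\sigma:=\e t,
\end{equation}
where $N$ is formed from $\tilde Y_\pm$ when $t>0$. Define
$$
G(\xi,\xi'):=g_{0,s}\big(U_{+,s}(\xi)+U_{-,s}(\xi')\big)-g_{0,s}(U_{+,s}(\xi))-g_{0,s}(U_{-,s}(\xi')).
$$
For fixed $\sigma$, Proposition \ref{waves} allows us to replace $N$ by $G(x-\sigma,-x-\sigma)$ in the integrand, with an error $o(1)$. Write $\chi_j=\frac12(1+(-1)^j)$ and apply \eqref{F3}. Up to $o(1)$ in the norm $\|\cdot\|$, the integrand becomes
$$
\tfrac12\Big[\tfrac{d}{d\xi}G(\xi,-\xi-2\sigma)\Big]_+(0)+\tfrac12\Big[\tfrac{d}{d\xi}G(-\xi-2\sigma,\xi)\Big]_-(0).
$$
The $\sigma$-integrals of $G(\xi,-\xi-2\sigma)$ and $G(-\xi-2\sigma,\xi)$ are $\frac12\Psi_{+,s}(U_{+,s}(\xi))$ and $\frac12\Psi_{-,s}(U_{-,s}(\xi))$. All errors are uniform in $s$, and \eqref{source} justifies dominated convergence in \eqref{born}. This proves \eqref{jump}.
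\end{proof}

\begin{rem}\label{unique}
The nonlinear term in \eqref{lat} has Lipschitz constant $C\e^2$ in $l^2$, and $e^{tD}$ is unitary. Two solutions therefore separate at most like $e^{C\e^2|t|}$. It follows that any solution converging to $Y_++Y_-$ at the rate $O(e^{-\e^{3/2}|t|})$ as $t\to-\infty$ equals $\yin$. The same holds for $\yout$ as $t\to+\infty$.
\end{rem}

We next carry the jump \eqref{jump} to the time $t_0$, when the waves are far apart. Given waves with centres $X_\pm(t)$, set
$$
\|v\|_\pm:=\|e^{a(\pm x-X_\pm)}v\| .
$$
Changing the centres by $O(1)$ gives equivalent norms.

\begin{lem}\label{carry}
Let $s=s(\e)$ be real, and let $\e^M\le\mu\le\e^2$ for a fixed $M$. Let $d_\pm$ be fixed functions which, with all their derivatives, are $O(e^{-\gamma|\xi|})$. Suppose that, at $t=0$,
\begin{equation}\label{hyp}
\|\yin-\yout\|_*\le C\mu,\qquad\Big\|\yin-\yout-\mu\sum_\pm[d_\pm]_\pm\Big\|=o(\mu).
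\end{equation}
Then $\yin$ extends to $t_0=\e^{-3/2}$, and in each of the norms $\|\cdot\|$, $\|\cdot\|_+$, $\|\cdot\|_-$,
\begin{equation}\label{after}
\yin(t_0)=\sum_\pm\big(\tilde Y_\pm+\mu[d_\pm]_\pm\big)(t_0)+o(\mu).
\end{equation}
\end{lem}

\begin{proof}
The difference $q:=\yin-\yout$ solves $\dot q+Dq=-\e^2D(Bq)$, where the sequence $B$ is bounded as long as $q$ is small in $l^\infty$. We have $\e^2t_0=\e^{1/2}$. Thus \eqref{F2} and Gronwall's inequality give
$$
\|q(t)\|+\sum_\pm\|e^{2a(\pm x-\e t)}q(t)\|\le C\mu,\qquad\|q(t)-e^{-tD}q(0)\|\le C\e^{1/2}\mu
$$
on $[0,t_0]$. By \eqref{F1}, $q$ does remain small in $l^\infty$. By \eqref{F3}, the difference $q-\mu\sum_\pm[d_\pm]_\pm$ is $o(\mu)$ in $\|\cdot\|$ at $t=t_0$. It is $O(\mu)$ with the weights $e^{2a(\pm x-\e t_0)}$, so it is $o(\mu)$ in $\|\cdot\|_\pm$ by the Cauchy--Schwarz inequality. Finally, by \eqref{inout}, $\yout-\tilde Y_+-\tilde Y_-$ is smaller than every power of $\e$ at $t=t_0$.
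\end{proof}

Theorem \ref{T1} follows on taking $s=0$, $\theta_\pm=0$ and $\mu=\e^2$.

\section{Comparison with the Toda lattice}

Here we compute the deformation of the waves for a potential satisfying \eqref{beta}. Define
$$
g_\e(w):=\e^{-4}\big(V_{\rm T}'(\e^2w)-\e^2w\big),\qquad h_\e(w):=\e^{-2m}(V'-V_{\rm T}')(\e^2w).
$$
On every disc, $g_\e\to w^2$ and $h_\e\to\beta w^m$ uniformly. The scaled lattice with potential $V$ has the nonlinearity $g_{\e,s}$ with $s=\e^{2m-4}$, whereas $s=0$ gives the Toda lattice.

\begin{prop}\label{todaprop}
There is a choice of $\theta_\pm$ such that, for $s=\e^{2m-4}$, the bounds \eqref{hyp} hold with $\mu=\e^{2m-2}$ and
\begin{equation}\label{dm}
d_\pm=b_\pm U_\pm'-\frac\beta4\sum_{l=2}^{m-1}\binom ml\Big(\int_\R U_\mp^{m-l}\Big)(U_\pm^l)',
\end{equation}
where $b_\pm$ are real constants.
\end{prop}

\begin{proof}
We recall the two-soliton solution of the Toda lattice \cite{Hi,To}. Define $k_\pm>0$ by $\sinh k_\pm=c_\pm k_\pm$, so that $k_\pm/\e\to\kappa_\pm$. Put
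$$
E_\pm:=e^{-2k_\pm(\pm(n-n_0)-c_\pm t)},\qquad B:=\frac{\cosh^2\frac12(k_++k_-)}{\cosh^2\frac12(k_+-k_-)},\qquad\Theta_n:=1+E_++E_-+BE_+E_- .
$$
Then $\Theta_n\ddot\Theta_n-\dot\Theta_n^2=\Theta_{n+1}\Theta_{n-1}-\Theta_n^2$. Consequently,
$$
r_n=\frac12\log\frac{\Theta_{n+1}\Theta_{n-1}}{\Theta_n^2},\qquad p_n=\frac12\frac d{dt}\log\frac{\Theta_n}{\Theta_{n-1}}
$$
solve \eqref{FPU} with $V=V_{\rm T}$. The same formulas with $1+E_\pm$ in place of $\Theta$ give single waves. Their scaled profiles are even and converge to $U_\pm$ in $\mathcal X$, so they are the waves $Y_\pm$ of Proposition \ref{waves} for $s=0$. Similarly, $1+BE_\pm$ gives $\tilde Y_\pm$ if we choose
$$
\theta_\pm:=\frac{\log B}{2\e k_\pm}\longrightarrow\theta_\pm^0=\frac{\kappa_\mp}2 .
$$

Observe that
$$
\Theta=(1+E_+)(1+E_-)+(B-1)E_+E_-,\qquad B\Theta=(1+BE_+)(1+BE_-)+B-1 .
$$
For $t<0$ the smaller of $E_\pm$ is at most $e^{-\gamma\e(|n-n_0|+|t|)}$, and for $t>0$ the larger is at least $e^{\gamma\e(|n-n_0|+t)}$. Hence the Toda solution converges in $l^2$, at the rate $e^{-\gamma\e|t|}$, to $Y_++Y_-$ as $t\to-\infty$ and to $\tilde Y_++\tilde Y_-$ as $t\to+\infty$. Remark \ref{unique} gives
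\begin{equation}\label{exact}
\yin(0)=\yout(0)\qquad\text{for }s=0 .
\end{equation}

We keep the same shifts $\theta_\pm$ for all $s$. Expanding \eqref{Psi} for the nonlinearity $w^2+s\beta w^m$, we obtain from \eqref{jump}
$$
d_{\pm,s}=\frac12\Big(\kappa_\mp-\int_\R U_{\mp,s}\Big)U_{\pm,s}'-\frac{s\beta}4\sum_{l=1}^{m-1}\binom ml\Big(\int_\R U_{\mp,s}^{m-l}\Big)(U_{\pm,s}^l)' .
$$
By \eqref{sech}, $d_{\pm,s}=sd_\pm+O(s^2)$ in $H^1$, with $d_\pm$ of the form \eqref{dm}. Consider the $l^2$-valued holomorphic function
$$
\mathcal D_\e(s):=\e^{-2}\big(\yin(0)-\yout(0)\big)-\sum_\pm[d_{\pm,s}]_\pm(0),\qquad|s|<s_0 .
$$
It vanishes at $s=0$ by \eqref{exact}, and $\sup_s\|\mathcal D_\e(s)\|\to0$ by \eqref{jump}. The Schwarz lemma gives $\|\mathcal D_\e(s)\|\le o(1)|s|$. Applied in the norm $\|\cdot\|_*$, it also gives $\|\yin(0)-\yout(0)\|_*\le C\e^2|s|$. Since $m\ge3$, the value $s=\e^{2m-4}$ tends to zero, and \eqref{hyp} follows with $\mu=\e^2s$.
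\end{proof}

\section{Long-time analysis after the collision}

From now on all solutions are real, and $g_\e$ denotes the full nonlinearity. In the setting of Theorem \ref{T3} it includes the term $\e^{2m-4}h_\e$, and it still converges to $w^2$. Theorem \ref{T2} and parts (ii) and (iii) of Theorem \ref{T3} will be deduced from one statement.

\begin{prop}\label{long}
Assume {\rm(A)} and {\rm(S)}, and suppose that \eqref{after} holds with $\mu$ and $d_\pm$ as in Lemma \ref{carry}. Then $\yin$ is global. There are waves $Y_\pm^\infty$ and a constant $b'>0$ such that $v:=\yin-Y_+^\infty-Y_-^\infty$ satisfies
\begin{equation}\label{decay}
\|v(t)\|\le C\mu,\qquad\|v(t)\|_\pm\le C\mu e^{-b'\e^3(t-t_0)},\qquad t\ge t_0 .
\end{equation}
The energy loss $\sum_\pm(H_\e(Y_\pm)-H_\e(Y_\pm^\infty))$ equals $(\Gamma+o(1))\mu^2$, and so does $\|v(t)\|^2$ for all sufficiently large $t$. Here
\begin{equation}\label{Gdef}
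\Gamma:=\sum_\pm\lim_{\tau\to\infty}\|z_\pm(\tau)\|_{L^2}^2,\qquad z_\pm(\tau):=e^{\tau\A_\pm}(1-\Pj_\pm)d_\pm .
\end{equation}
\end{prop}

\subsection{The linearized flow}

Let $\hat Y_+=Z_+(\lambda,X(t))$ be a wave with $|\lambda-\lambda_+|\le\e$, and consider
\begin{equation}\label{lin}
\dot v+Dv+\e^2D\big(\chi g_\e'(\hat Y_+)v\big)=0 .
\end{equation}
Let $Jv$ be the function with Fourier support in $|k|\le2\pi/\e$ that takes the value $e^{a\xi_j}v_j$ at $\xi_j:=x_j-X(t)$. By the sampling theorem, $\|Jv\|_{L^2}=\|v\|_+$. If $v_j=z(\xi_j)$ with $e^{a\xi}z\in H^1$ fixed, then $Jv\to e^{a\xi}z$ in $L^2$, uniformly in $X$. This is clear when $e^{a\xi}z$ has compact Fourier support, and \eqref{F1} gives the general case.

The next lemma is a finite-time version of the linear estimates in \cite{FP,Mi2}.

\begin{lem}\label{linlem}
For each $T>0$, solutions of \eqref{lin} satisfy $\|v(t)\|_+\le C_T\|v(0)\|_+$ for $0\le t\le T\e^{-3}$. For each $\tau>0$, uniformly in $\lambda$ and $X(0)$,
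$$
\big\|Jv(\tau\e^{-3})-e^{a\xi}e^{\tau\A_+}e^{-a\xi}Jv(0)\big\|_{L^2}\le o(1)\,\|v(0)\|_+ .
$$
\end{lem}

\begin{proof}
The function $f(\tau):=Jv(\tau\e^{-3})$ solves $f_\tau=\ell_\e f-\delta_\e B_\e(\tau)f$. Here $B_\e f$ is the band-limited interpolant of $\chi_jg_\e'(W(\xi_j))f(\xi_j)$. With $\zeta:=ik-a$, the multipliers $\ell_\e$ and $\delta_\e$ have the symbols
$$
\ell_\e=\e^{-3}\big(\e c\zeta-2\sinh(\e\zeta/2)\big),\qquad\delta_\e=2\e^{-1}\sinh(\e\zeta/2).
$$
These converge locally uniformly to $\frac\lambda2\zeta-\frac1{24}\zeta^3$ and $\zeta$, with $\lambda=\lambda_+$. For $|k|\le2\pi/\e$, we have $|\delta_\e|\le C(1+|k|)$ and
$$
{\rm Re}\,\ell_\e=\e^{-3}\big(2\sinh(\e a/2)\cos(\e k/2)-\e ca\big)\le C-k^2/C .
$$
Extend $e^{\tau\ell_\e}$ and $\delta_\e e^{\tau\ell_\e}$ by zero to all $k$. For $0<\tau\le T$ they are bounded by $C_T$ and $C_T\tau^{-1/2}$. For fixed $\tau>0$ they tend to zero as $|k|\to\infty$, uniformly in $\e$, and so they converge uniformly in $k$ as $\e\to0$.

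The operators $B_\e$ are uniformly bounded. Their kernel in Fourier variables is the Riemann sum
$$
\frac\e{4\pi}\sum_{j\text{ even}}g_\e'(W(\xi_j))e^{-i(k-k')\xi_j}.
$$
It converges, locally uniformly in $(k,k')$, to the kernel of multiplication by $\frac12g'(U_+)$.

Now expand $f$ by iterating Duhamel's formula. The term of order $N$ is
$$
(-1)^N\!\!\int_{0<\tau_1<\dots<\tau_N<\tau}\!\!\delta_\e e^{(\tau-\tau_N)\ell_\e}B_\e\cdots\delta_\e e^{(\tau_2-\tau_1)\ell_\e}B_\e e^{\tau_1\ell_\e}f(0)\,d\tau_1\cdots d\tau_N ,
$$
and its norm is at most $C_T^{N+1}(N!)^{-1/2}\|f(0)\|_{L^2}$. This proves the first assertion. Each factor $B_\e$ stands between two multipliers that are uniformly small at high frequencies. Hence each integrand converges in operator norm. By dominated convergence, the series converges in operator norm to the corresponding series for $e^{a\xi}e^{\tau\A_+}e^{-a\xi}$.
\end{proof}

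Fix $T$ with $Ke^{-bT}\le\frac18$. By Proposition \ref{waves}, $J\partial_XZ_+\to-e^{a\xi}U_+'$ and $J\partial_\lambda Z_+\to e^{a\xi}\partial_\lambda U_+$. Thus, by (S) and Lemma \ref{linlem}, for small $\e$ every solution of \eqref{lin} admits real numbers $\alpha,\alpha'$ such that
\begin{equation}\label{contract}
\big\|(v-\alpha\partial_\lambda Z_+-\alpha'\partial_XZ_+)(T\e^{-3})\big\|_+\le\tfrac14\|v(0)\|_+,\qquad|\alpha|+|\alpha'|\le C\|v(0)\|_+ .
\end{equation}
The initial time is immaterial. By reflection, the same statements hold for waves moving to the left.

\subsection{Proof of the bound (\ref{decay})}

We first derive two estimates on an interval $[t',t'+T\e^{-3}]$ with $t'\ge t_0$. Let $\hat Y_\pm$ be waves whose parameters are within $\e$ of $\lambda_\pm$ and whose centres satisfy $X_++X_-\ge\e t$. Put
$$
\hat Y:=\hat Y_++\hat Y_-,\qquad v:=\yin-\hat Y,\qquad\rho:=\|v\|_++\|v\|_-,\qquad\omega(t):=e^{-a\e t/2}.
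$$
We work as long as $\|v\|\le\e^{7/4}$, which implies $\|v\|_{l^\infty}\le2\e^{5/4}$.

The function $v$ solves \eqref{lin} with a right-hand side $-\e^2D\chi R$, where
$$
|R|\le C\big(v^2+|\hat Y_-|\big),\qquad\|R\|_+\le C\big(\e^{5/4}\|v\|_++\omega^2\big).
$$
Let $v_\pm^{\rm lin}$ solve the equation linearized at $\hat Y_\pm$, with $v_\pm^{\rm lin}(t')=v(t')$. Duhamel's formula and Lemma \ref{linlem} bound $\|v-v_+^{\rm lin}\|_+$ by $C\e^{-1}\sup\|R\|_+$. Since $\omega(t_0)$ is smaller than every power of $\e$, we obtain, for both signs,
\begin{equation}\label{nearlin}
\|v(t)-v_\pm^{\rm lin}(t)\|_\pm\le C\big(\e^{1/4}\rho(t')+\omega(t')\big).
\end{equation}

The second estimate concerns the energy expanded around $\hat Y$, as in Section 4 of \cite{DP}. Let $\Phi_j(w):=w+\e^2\chi_jg_\e(w)$ and $e_j(w):=\int_0^w\Phi_j$. Define
$$
\E:=\e\sum_j\big[e_j(\hat Y_j+v_j)-e_j(\hat Y_j)-\Phi_j(\hat Y_j)v_j\big]=\big(1+O(\e^2)\big)\|v\|^2 .
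$$
The residual $\partial_t\hat Y+D\Phi(\hat Y)$ has norm at most $C\e^2\omega^2$. Since $D$ is skew-symmetric, differentiation gives
\begin{equation}\label{balance}
\frac{d\E}{dt}=\e^3\sum_{j\text{ even}}\big[g_\e(\hat Y_j+v_j)-g_\e(\hat Y_j)-g_\e'(\hat Y_j)v_j\big]\partial_t\hat Y_j+O(\e^2\omega^2).
\end{equation}
We have $|\partial_t\hat Y_\pm|\le C\e e^{-\gamma|\pm x-X_\pm|}$ and $2a\le\gamma$. Therefore
\begin{equation}\label{dE}
|d\E/dt|\le C\e^3\rho^2+C\e^2\omega^2 .
\end{equation}
Consequently $\E^{1/2}$ increases by at most $C(\rho(t')+\omega(t'))$ on the interval.

We apply these estimates on the intervals $[t_\nu,t_{\nu+1}]$, where $t_\nu:=t_0+\nu T\e^{-3}$. On the interval with index $\nu$ we use waves $\hat Y_\pm^\nu$, beginning with $\hat Y_\pm^0=\tilde Y_\pm$. Let $\rho_\nu$ be the corresponding value of $\rho(t_\nu)$. By \eqref{after}, $\rho_0+\E^{1/2}(t_0)\le C\mu$.

At time $t_{\nu+1}$, apply \eqref{contract} to $v_\pm^{\rm lin}$ and replace the parameters $(\lambda,X)$ of each wave by $(\lambda+\alpha,X+\alpha')$. This defines $\hat Y_\pm^{\nu+1}$. The Taylor remainder of this change is $O(\rho_\nu^2)$, and the weights change by factors $1+O(\rho_\nu)$. The change of one wave is $O(\omega^2)$ in the weighted norm of the other. As long as $\rho_\nu\le\e$, the bounds \eqref{contract} and \eqref{nearlin} therefore yield
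$$
\rho_{\nu+1}\le\tfrac13\rho_\nu+C\omega(t_\nu).
$$
For small $\e$ we have $\omega(t_\nu)\le\mu2^{-\nu}$, so $\rho_\nu\le C\mu2^{-\nu}$ by induction.

To follow $\E$ across $t_{\nu+1}$, write $\E=\e\sum_jq_jv_j^2$ with $q_j:=\int_0^1(1-\vartheta)\Phi_j'(\hat Y_j+\vartheta v_j)d\vartheta$. The change of waves alters $v$ by $O(\rho_\nu)$ in $\|\cdot\|$ and alters $q$ by $O(\rho_\nu)$ in $l^\infty$. Hence $\E^{1/2}$ jumps by at most $C\rho_\nu$. Summing over $\nu$ gives $\|v\|\le C\mu\le\frac12\e^{7/4}$. The total change of the parameters is also $O(\mu)$. All the provisional assumptions are thus preserved, and the solution is global.

On $[t_\nu,t_{\nu+1}]$, the parameters $(\lambda,X(t))$ of $\hat Y_\pm^{\nu'}$ and $\hat Y_\pm^{\nu'+1}$ with $\nu'\ge\nu$ differ by at most $C(1+\nu'-\nu)\rho_{\nu'}$. Indeed, the slopes $\dot X$ differ by $O(\e^3\rho_{\nu'})$. The waves therefore converge to waves $Y_\pm^\infty$, whose parameters on this interval are within $C\mu2^{-\nu}$ of those of $\hat Y_\pm^\nu$. This proves \eqref{decay}.

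\subsection{The radiated energy}

Take now $\hat Y_\pm=Y_\pm^\infty$. By \eqref{decay} and \eqref{dE}, $\E$ has a limit $\E_\infty$ as $t\to+\infty$. The term $\sum_j\Phi_j(\hat Y_j)v_j$ tends to zero by \eqref{decay}. Comparing the conserved energy at $t=-\infty$ and $t=+\infty$, we find
$$
\sum_\pm\big(H_\e(Y_\pm)-H_\e(Y_\pm^\infty)\big)=\E_\infty .
$$
It remains to show that $\mu^{-2}\E_\infty\to\Gamma$ as $\e\to0$.

At $t_0$, the parameters of $Y_\pm^\infty$ and $\tilde Y_\pm$ differ by $O(\mu)$. Take any sequence $\e\to0$, and pass to a subsequence along which these differences, divided by $\mu$, converge. Then \eqref{after} gives
$$
\mu^{-1}v(t_0)=\sum_\pm[z_\pm^0]_\pm(t_0)+o(1)
$$
in all three norms, where $z_\pm^0-d_\pm$ lies in the range of $\Pj_\pm$. The bound \eqref{nearlin} holds with any fixed number in place of $T$. Together with Lemma \ref{linlem}, it shows that, for each $\tau>0$,
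$$
\big\|\mu^{-1}v_j-(\pm1)^j(e^{\tau\A_\pm}z_\pm^0)(\pm x_j-X_\pm)\big\|_\pm\to0\qquad\text{at }t=t_0+\tau\e^{-3}.
$$
By \eqref{decay}, $e^{\tau\A_\pm}z_\pm^0$ decays in $L_a^2$. As $\A_\pm$ is nilpotent on the range of $\Pj_\pm$, this forces $\Pj_\pm z_\pm^0=0$. Hence $z_\pm^0=z_\pm(0)$, whatever the subsequence.

We integrate \eqref{balance} in time and let $\e\to0$. The bounds \eqref{decay} and \eqref{dE} justify dominated convergence in $\tau$, and we obtain
$$
\mu^{-2}\E_\infty\to\sum_\pm\Big(\|z_\pm(0)\|_{L^2}^2-\frac12\int_0^\infty\!\!\int_\R g''(U_\pm)U_\pm'z_\pm^2\,d\xi\,d\tau\Big).
$$
The functions $z_\pm$ are Schwartz-class solutions of $z_\tau=\A_\pm z$, and so
\begin{equation}\label{L2}
\frac d{d\tau}\|z_\pm\|_{L^2}^2=-\frac12\int_\R g''(U_\pm)U_\pm'z_\pm^2\,d\xi .
\end{equation}
The limits in \eqref{Gdef} therefore exist, and $\mu^{-2}\E_\infty\to\Gamma$. This completes the proof of Proposition \ref{long}.

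\subsection{Proof of Theorem \ref{T2}}

Apply Proposition \ref{long} with $\mu=\e^2$ and with $d_\pm$ from Theorem \ref{T1}. The bound \eqref{decay} implies \eqref{local}. We only have to decide when $\Gamma$ can vanish.

Drop the index $\pm$, and suppose that $\|z(\tau)\|_{L^2}\to0$. The function $\A z$ is also a solution that decays exponentially in $L_a^2$. By \eqref{L2} it is bounded in $L^2$, so $z$ is bounded in $H^3$ and tends to zero in $H^1$. The conserved quantities $\langle z,U\rangle$ and $\langle Lz,z\rangle$ must then be zero.

Write $z(0)=d+\alpha\partial_\lambda U+\alpha'U'$. Since $d$ is odd and $\langle\partial_\lambda U,U\rangle\neq0$, we have $\alpha=0$, and $z(0)$ is odd. The function $U'$ vanishes only at the origin. By Sturm's theory, $L$ is nonnegative on odd functions, with kernel spanned by $U'$. Thus $z(0)$, and with it $d$, is a multiple of $U'$. This means that $\Psi$ is linear on the range of $U$, and Theorem \ref{T2} follows.

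\subsection{Proof of the formula (\ref{Gamma})}

In the setting of Theorem \ref{T3}, condition (S) holds by \cite{PW}. By Proposition \ref{todaprop} and Lemma \ref{carry}, we can apply Proposition \ref{long} with $\mu=\e^{2m-2}$ and with $d_\pm$ given by \eqref{dm}. In the original variables, $H=\e^3H_\e$, and $\frac12\|\cdot\|_{l^2}^2$ corresponds to $\e^3\|\cdot\|^2$. Since $\e^3\mu^2=\e^{4m-1}$, parts (ii) and (iii) hold for $\yin$ once we show that
$$
\lim_{\tau\to\infty}\|z_\pm(\tau)\|_{L^2}^2=\Gamma_\pm .
$$

We use the squared eigenfunctions of KdV theory \cite{Sa}. Drop the index $\pm$ and put
$$
\psi_k(\xi):=e^{2ik\xi}\frac{(k+i\kappa\tanh\kappa\xi)^2}{k^2+\kappa^2},\qquad\M z(k):=\int_\R z\psi_k\,d\xi,\qquad\mathcal Fz(k):=\int_\R ze^{2ik\xi}d\xi .
$$
Differentiation shows that $12L\psi_k'=8ik(k^2+\kappa^2)\psi_k$. The flow $e^{\tau\A}$ thus multiplies $\M z(k)$ by $e^{-ik(k^2+\kappa^2)\tau/3}$. Applying this to $U'$ and $\partial_\lambda U$ shows that $\M$ annihilates both. Hence $|\M z(\tau)|=|\M d|$ for all $\tau$.

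Expand $\psi_k$ in powers of $1+\tanh\kappa\xi$. The coefficients are bounded in $k$, and Plancherel's theorem gives
$$
\Big\|\M z-\frac{k-i\kappa}{k+i\kappa}\mathcal Fz\Big\|_{L^2}\le C\|(1+\tanh\kappa\xi)z\|_{L^2}\le C\|z\|_{L_a^2}.
$$
The right-hand side tends to zero as $\tau\to\infty$, and $\|\mathcal Fz\|_{L^2}^2=\pi\|z\|_{L^2}^2$. Therefore
\begin{equation}\label{planch}
\lim_{\tau\to\infty}\|z(\tau)\|_{L^2}^2=\pi^{-1}\|\M d\|_{L^2}^2 .
\end{equation}

We claim that
\begin{equation}\label{magic}
\M\big[(U^l)'\big]=\frac{l-1}{l+1}\,\mathcal F\big[(U^l)'\big],\qquad l\ge1 .
\end{equation}
By scaling we may take $\kappa=1$. Let $S:=\sech^2\xi$ and $F_l:=\mathcal F[S^l]$. The identities $(S^l)'=-2lS^l\tanh\xi$ and $(S^l)''=4l^2S^l-2l(2l+1)S^{l+1}$ give
$$
\mathcal F[S^l\tanh\xi]=\frac{ik}lF_l,\qquad F_{l+1}=\frac{2(k^2+l^2)}{l(2l+1)}F_l .
$$
Using $\tanh^2\xi=1-S$, we compute
\begin{align*}
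(k^2+1)\M[(S^l)']&=-2ikl\Big(\frac{k^2-1+2l}lF_l-\frac{2l+1}{l+1}F_{l+1}\Big)\\
&=-2ik\,\frac{l-1}{l+1}(k^2+1)F_l .
\end{align*}
Since $\mathcal F[(S^l)']=-2ikF_l$, this proves \eqref{magic}.

Substituting \eqref{dm} and \eqref{magic} into \eqref{planch} gives \eqref{Gamma}. The sum in \eqref{Gamma} is a nonconstant polynomial in $U_\pm$, because $m\ge3$ and its coefficients are positive. Hence $\Gamma_\pm>0$.

\section{Uniqueness of the incoming solution}

We finish with part (i) of Theorem \ref{T3}, in which no rate of convergence is assumed. We use the following theorem of Mizumachi \cite{Mi1}. Let $V$ be smooth with $V''(0)>0$ and $V'''(0)\ne0$, and consider a sufficiently small solitary wave of \cite{FP}. For every $\eta>0$ there is $\delta>0$ such that a solution starting within $\delta$ of the wave in $l^2$ stays within $\eta$ of the set of its translates at all later times.

Fix a small $\e$. Let $y$ solve \eqref{lat} with $\|y-Y_+-Y_-\|\to0$ as $t\to-\infty$. We first show that $y$ is exponentially small between the two waves, by a monotonicity argument of the kind used in \cite{Ma,Mi1}. Put $c_*:=1+\gamma^2\e^2/4$, so that $c_*<c_{\min}:=\min_\pm c_\pm$. For $t\le t_*<0$, define
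$$
\varrho_j(t):=\cosh(ax_j)e^{a\e c_*(t-t_*)},\qquad\phi_j:=\frac1{1+\varrho_j},\qquad I(t):=\sum_j\phi_je_j(y_j).
$$
With $f_j:=\Phi_j(y_j)$, summation by parts gives
$$
\dot I=-a\e c_*\sum_j\varrho_j\phi_j^2e_j(y_j)+\sum_j(\phi_{j+1}-\phi_j)f_jf_{j+1}.
$$
We have
$$
|\phi_{j+1}-\phi_j|\le2\sinh(a\e/4)\sqrt{\varrho_j\varrho_{j+1}}\,\phi_j\phi_{j+1},\qquad f_j^2\le2(1+C\e^2|y_j|)\,e_j(y_j).
$$
It follows that
$$
\dot I\le\sum_j\varrho_j\phi_j^2e_j(y_j)\Big[4\sinh(a\e/4)\big(1+C\e^2|y_j|\big)-a\e c_*\Big].
$$
Since $a\le\gamma/8$, the bracket is negative wherever $|y_j|$ is below a small constant. If $|t_*|$ is large, all other sites lie within a bounded distance of the two centres. At these sites,
$$
\varrho_j\phi_j^2\le\varrho_j^{-1}\le C_\e e^{-a\e|t_*|}e^{-a\e(c_{\min}-c_*)(t_*-t)}.
$$
The same bound on $\varrho_j^{-1}$ and the assumed convergence show that $I(t)\to0$ as $t\to-\infty$. Integration gives $I(t_*)\le C_\e e^{-a\e|t_*|}$. Consequently,
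\begin{equation}\label{middle}
|y_0(t)|+|y_1(t)|\le C_\e e^{-a\e|t|/2}\qquad\text{for large negative }t .
\end{equation}

By \eqref{middle}, the truncated sequence $\mathbf 1_{j\le0}\,y$ solves \eqref{lat} up to an error $O(e^{-a\e|t|/2})$ in $l^2$. The rate $a\e/2$ is much larger than the Lipschitz constant $C\e^2$. The contraction argument for \eqref{duh}, now in $l^2$ and for large negative $t$, gives an exact solution $y^+$ with
$$
\|y^+-\mathbf 1_{j\le0}\,y\|=O(e^{-a\e|t|/2}).
$$
In particular, $y^+-Y_+\to0$ as $t\to-\infty$. Apply Mizumachi's theorem with initial times $-N/c_+$, $N\to\infty$, at which $Y_+$ is a lattice translate of $Y_+(0)$. It shows that $y^+(t)$ is at distance zero from the closed set $\{Z_+(\lambda_+,X):X\in\R\}$. Thus $y^+$ is a translate of $Y_+$, and the convergence at $-\infty$ gives $y^+=Y_+$.

The same argument applies to $\mathbf 1_{j\ge1}\,y$ and $Y_-$. Hence $\|y-Y_+-Y_-\|=O(e^{-a\e|t|/2})$, and Remark \ref{unique} gives $y=\yin$. The proof of Theorem \ref{T3} is complete.

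\section{Discussion}

Theorem \ref{T3} explains why small FPU waves look like true solitons. Their energy is of order $\e^3$, so the fraction lost in a head-on collision is of order $\e^{4(m-1)}$. For the $\alpha$-chain this is the fourth power of the amplitude. The exponent records the order of contact between $V$ and the Toda potential, and the constant records the size $|\beta|$ of the first discrepancy.

Integrability of the Toda lattice enters only through the identity \eqref{exact}. Analyticity of $V$ is used for the Schwarz lemma, and to ensure that a potential different from $V_{\rm T}$ differs from it at a finite order. The argument gives no lower bound for a smooth potential with the same Taylor series as $V_{\rm T}$.

Three questions are not settled here. First, an overtaking collision lasts for a time of order $\e^{-3}$, so the contraction argument of Section 4 does not apply to it. Second, for a fixed potential we treat only small waves whose amplitudes have a fixed ratio. Third, we have not verified (S) for the logarithmic nonlinearity of \cite{DP}. For precompressed granular chains, the deformation in Theorem \ref{T1} is therefore unconditional, while the energy loss in Theorem \ref{T2} depends on (S).

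\end{document}
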